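\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath, amsthm, amssymb, mathtools}
\usepackage{a4wide}

\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\arsinh}{arsinh}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\H}{\mathbb{H}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\ev}{\mathrm{ev}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The spectral expansion of the intersection form]{The spectral expansion of the intersection form and the Weil--Petersson metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

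\begin{abstract}
We diagonalize Bonahon's intersection form on the geodesic currents of a hyperbolic surface of finite area $A$. The intersection number of two currents is a regularized sum of products of their periods against Maass forms and holomorphic cusp forms, each divided by the Casimir eigenvalue. If the intersections are weighted by the sine of their angle, the only holomorphic forms which survive are the quadratic differentials, and we get a formula for the Weil--Petersson pairing of gradients of length functions. We use it to show that the Weil--Petersson distance is at most $\sqrt{A}$ times Thurston's Lipschitz distance. For closed surfaces of any genus, the best constant in this inequality lies between $0.85\sqrt{A}$ and $0.99\sqrt{A}$. We also give a criterion for the equidistribution of closed geodesics which involves only finitely many quantities.
\end{abstract}

\maketitle

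\section{Introduction}

In \cite{linch}, Linch proved that the Weil--Petersson distance on the Teichm\"uller space of a hyperbolic surface of area $A$ is at most $\sqrt{A}$ times the Teichm\"uller distance. Thurston \cite{thurston} later introduced a distance based on Lipschitz maps. It is at most twice the Teichm\"uller distance and can be much smaller, see \cite{choirafi}, so one may ask whether Linch's inequality remains true for it. By a duality due to Thurston, this amounts to a lower bound for the Weil--Petersson gradient of the length $\ell_{\mu}$ of a measured lamination $\mu$. Bonsante, Seppi and Tamburelli \cite{bst} showed that $\|\nabla \ell_{\mu}\| \geq a\,\ell_{\mu}/A$ with a universal constant $a>0$, which gives the inequality with a multiple of $A$ in place of $\sqrt{A}$. Further comparisons of these metrics, with constants depending on the topology, were made by Huang, Ohshika, Pan and Papadopoulos \cite{hopp}. To our knowledge, the correct dependence on the topology has remained open.

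Here we answer the question affirmatively, and we show that the order $\sqrt{A}$ is best possible. The proof rests on an exact spectral formula for the intersection number of two geodesic currents, which is of independent interest. To keep the notation light, we state the results for a closed surface $X = \Gamma\backslash\H$ of genus $g$ and area $A = 4\pi(g-1)$ in this introduction. Surfaces with cusps are included from Section~\ref{section preliminaries} on.

\subsection{The spectral expansion of the intersection form}
A geodesic current $\mu$ on $X$ can be viewed as a finite measure on the unit tangent bundle $T^{1}X$ which is invariant under the geodesic flow and under reversal of direction. Its length $\ell(\mu)$ is its total mass. Closed geodesics and measured laminations are examples. Bonahon \cite{bonahon86, bonahon88} extended the geometric intersection number of closed geodesics to a bilinear form $i(\mu,\nu)$ on currents. More generally, we write $i_{F}(\mu,\nu)$ for the form in which a crossing at the angle $\theta$ is counted with the weight $F(\theta)$.

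We choose an orthonormal basis of non-constant real eigenfunctions of the Laplacian $\Delta \geq 0$ on $X$, and for each even $k \geq 2$ an orthonormal basis of the holomorphic $k$-differentials. We regard all of these as functions on $T^{1}X$ and denote their union by $\mathcal{B}$. For $\varphi \in \mathcal{B}$ we let $\mu(\varphi) = \int \varphi \, d\mu$ be the period of $\varphi$ along $\mu$. If $\varphi$ is an eigenfunction with eigenvalue $s(1-s)$, we put
\begin{align}\label{eq omega maass}
\lambda_{\varphi} = s(1-s), \qquad \omega_{\varphi} = \frac{2\,\Gamma\left(\frac{1+s}{2}\right)\Gamma\left(1-\frac{s}{2}\right)}{\Gamma\left(\frac{s}{2}\right)\Gamma\left(\frac{1-s}{2}\right)},
\end{align}
and if $\varphi$ is a $k$-differential, we put
\begin{align}\label{eq omega holomorphic}
\lambda_{\varphi} = k(1-k), \qquad \omega_{\varphi} = \frac{2\,\Gamma\left(k+\frac{1}{2}\right)}{\sqrt{\pi}\,\Gamma(k)}.
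\end{align}
In both cases $\omega_{\varphi} > 0$. We set $\langle \mu,\nu\rangle_{\varphi} = \omega_{\varphi}\Re\big(\mu(\varphi)\overline{\nu(\varphi)}\big)$.

\begin{theorem}\label{theorem expansion introduction}
For any two geodesic currents $\mu,\nu$ on $X$ we have
\[
i(\mu,\nu) = \frac{2}{\pi}\lim_{\substack{n \to \infty \\ n \text{ even}}}\Bigg(\frac{\ell(\mu)\ell(\nu)}{A} + \sum_{\varphi \in \mathcal{B}}\left(\frac{1}{\lambda_{\varphi}} - \frac{1}{\lambda_{\varphi}+n(n+1)}\right)\langle \mu,\nu\rangle_{\varphi}\Bigg).
\]
For each even $n \geq 2$ the series converges absolutely, and the right-hand side without the limit equals $i_{F}(\mu,\nu)$ for $F(\theta) = 1-P_{n}(\cos\theta)$, where $P_{n}$ is the Legendre polynomial.
\end{theorem}

The version with cusps and with general weights is Theorem~\ref{theorem expansion}, together with Corollary~\ref{corollary expansion}.

\begin{remark}
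\begin{enumerate}
\item The number $\lambda_{\varphi}$ is the eigenvalue of the Casimir operator on $\varphi$. In this sense the intersection form is the inverse of the Casimir operator. It is positive on the Laplace eigenfunctions and negative on the holomorphic differentials.
\item Pitt \cite{pitt} and Martin, McKee and Wambach \cite{mmw} found sum formulas for the periods of Laplace eigenfunctions along two closed geodesics. Their geometric sides involve the common perpendiculars as well as the crossings. Lalley \cite{lalley} wrote intersection numbers as integrals of a kernel on $T^{1}X$. Jung and Sardari \cite{jungsardari} studied the full spectral expansion of such a kernel on the modular surface and derived asymptotic formulas from it. We start from the same kind of kernel. The new point is that its contribution from each representation can be evaluated in closed form, for arbitrary currents.
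\end{enumerate}
\end{remark}

\subsection{The gradient of the length function}
The length of a current $\mu$ defines a function $\ell_{\mu}$ on Teichm\"uller space. We normalize the Weil--Petersson norm to be the $L^{2}$-norm of harmonic Beltrami differentials, and we let $\nabla\ell_{\mu}$ be the gradient of $\ell_{\mu}$ at $X$. It is given by the periods of the quadratic differentials along $\mu$. For the weight $F(\theta) = \sin\theta$, all other holomorphic differentials drop out of the spectral expansion.

\begin{theorem}\label{theorem gradient introduction}
For any two geodesic currents $\mu,\nu$ on $X$ we have
\[
\langle \nabla\ell_{\mu},\nabla\ell_{\nu}\rangle_{\WP} = 2\big\langle (\Delta+2)^{-1}\mu,\nu\big\rangle - 2\,i_{\sin}(\mu,\nu),
\]
where in the first term on the right $\mu$ and $\nu$ are projected to measures on $X$. In particular, every measured lamination $\mu$ satisfies
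\[
\|\nabla \ell_{\mu}\|_{\WP} \geq \frac{\ell(\mu)}{\sqrt{A}}.
\]
\end{theorem}

See Theorem~\ref{theorem gradient} for surfaces with cusps, and Proposition~\ref{proposition lower bound} for a slightly better constant.

\begin{remark}
For closed geodesics, Riera \cite{riera} expressed the same pairing as a sum over pairs of lifts to $\H$, and the bound in \cite{bst} comes from an analysis of this sum. The operator $(\Delta+2)^{-1}$ is familiar from the second variation of length, compare \cite{wolf, wolpert}. The advantage of the above formula is that the term $\ell(\mu)^{2}/A$ appears as the contribution of the constant function to a sum of squares.
\end{remark}

\subsection{The Thurston metric}
The Thurston distance $d_{\Th}(X,X')$ between two points of the Teichm\"uller space $\mathcal{T}_{g}$ is the logarithm of the least Lipschitz constant of a homeomorphism $X \to X'$ compatible with the markings. It is not symmetric. We let $d_{\WP}$ be the Weil--Petersson distance.

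\begin{theorem}\label{theorem thurston introduction}
For every genus $g \geq 2$ we have
\[
0.85\,\sqrt{A} \;<\; \sup_{\substack{X,X' \in \mathcal{T}_{g} \\ X \neq X'}}\frac{d_{\WP}(X,X')}{d_{\Th}(X,X')} \;<\; 0.99\,\sqrt{A}.
\]
\end{theorem}

The upper bound also holds in the presence of cusps, see Theorem~\ref{theorem thurston}. We do not determine the exact value of the supremum.

\subsection{Equidistribution}
Weyl's criterion tests the equidistribution of a sequence of closed geodesics against infinitely many functions. The case $n = 2$ of Theorem~\ref{theorem expansion introduction} shows that $6g-5$ real quantities are enough.

\begin{theorem}\label{theorem equidistribution introduction}
Let $\mu_{j}$ be a sequence of geodesic currents on $X$ with $\ell(\mu_{j}) = 1$. Then $\mu_{j}$ converges weakly to the normalized volume on $T^{1}X$ if and only if
\[
\nabla\ell_{\mu_{j}} \to 0 \qquad \text{and} \qquad i_{\sin^{2}}(\mu_{j},\mu_{j}) \to \frac{4}{3\pi A}.
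\]
\end{theorem}

We close the introduction with an outline. Section~\ref{section preliminaries} fixes the notation for geodesic currents and recalls the spectral decomposition of the unit tangent bundle.

Section~\ref{section periods} determines the periods of a current in a single representation and bounds them on average. The spectral expansion of the weighted intersection forms is proved in Section~\ref{section expansion}.

In Section~\ref{section gradient} we derive the formula for the Weil--Petersson pairing and estimate the gradient of the length of a lamination from both sides. Section~\ref{section applications} contains the applications to the Thurston metric and to equidistribution.

\section{Preliminaries}\label{section preliminaries}

\subsection{The unit tangent bundle}
We identify $G = \PSL_{2}(\R)$ with the unit tangent bundle of $\H$. Then the geodesic flow and the rotation of tangent vectors by the angle $\theta \in \R/2\pi\Z$ are given by right multiplication with one-parameter groups $a_{t}$ and $k_{\theta}$. We normalize the Haar measure to be the product of the hyperbolic area and $d\theta/2\pi$. We write $R$ for the action of $G$ on functions by right translation, and $\mathcal{X}$ for the generator of the geodesic flow. A function $\phi$ has weight $m \in \Z$ if $R(k_{\theta})\phi = e^{im\theta}\phi$.

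From now on $\Gamma \subset G$ is a torsion-free lattice, $X = \Gamma\backslash \H$ has area $A$, and $Y = \Gamma\backslash G$ is its unit tangent bundle. Implied constants may depend on $\Gamma$.

\subsection{Geodesic currents}
A geodesic current is a $\Gamma$-invariant Radon measure $\tilde{\mu}$ on the space of oriented geodesics in $\H$ which is invariant under reversal of the orientation. Its product with arc length is a measure $\mu^{G}$ on $G$, which descends to a measure $\mu$ on $Y$ invariant under $a_{t}$ and $k_{\pi}$. We always assume that $\mu$ has compact support, and we put $\ell(\mu) = \mu(Y)$. A closed geodesic gives the mass $1/2$ to each of its oriented lifts.

Let $\mathcal{P}$ be the set of pairs of oriented geodesics in $\H$ which cross transversally, and let $\theta \in (0,\pi)$ be their angle. We call $F$ a \emph{weight function} if it is a smooth real function on $[0,\pi]$ with $F(\pi-\theta) = F(\theta)$. For such $F$ we define
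\[
i_{F}(\mu,\nu) = \int_{\Gamma\backslash\mathcal{P}}F(\theta)\,d(\tilde{\mu}\times\tilde{\nu}).
\]
The measure of $\Gamma\backslash \mathcal{P}$ is finite, since the crossing points lie over a compact subset of $X$. For $F = 1$ we get Bonahon's form $i(\mu,\nu)$. If $\mu$ is a measured lamination, then $i_{F}(\mu,\mu) = 0$ for every $F$.

\subsection{Automorphic representations}
We recall the decomposition of $L^{2}(Y)$, for which we refer to \cite{borel}. The orthogonal complement of the constants is a direct integral of unitary representations $\rho$ over a measure space $\Pi = \bigcup_{k \geq 0}\Pi_{k}$.

The set $\Pi_{0}$ is indexed by an orthonormal basis of the non-constant real $L^{2}$-eigenfunctions of $\Delta$, with the counting measure, and by the Eisenstein series $E_{\mathfrak{a}}(z,1/2+it)$ for the cusps $\mathfrak{a}$ and $t \in \R$, with the measure $dt/4\pi$. We let $\varphi_{\rho}$ be the corresponding function and $\lambda_{\rho}$ its eigenvalue. These eigenvalues are bounded below by a positive constant. All weights $m \in \Z$ occur in $\rho$.

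For $k \geq 1$ the set $\Pi_{k}$ is indexed by an orthonormal basis of the cuspidal holomorphic $k$-differentials $f(z)dz^{k}$, with the counting measure. We put $\varphi_{\rho}(z,\xi) = f(z)\xi^{k}$ for a unit tangent vector $\xi$ at $z$, and $\lambda_{\rho} = k(1-k)$. Here $\rho$ denotes the sum of the two discrete series representations generated by $\varphi_{\rho}$ and $\overline{\varphi_{\rho}}$. The weights occurring in $\rho$ are those with $|m| \geq k$.

For $\rho \in \Pi_{k}$ with $k \geq 0$ we write $\lambda_{\rho} = s(1-s)$, where $0 < \Re(s) < 1$ if $k = 0$, and $s = k$ otherwise. We abbreviate
\[
B_{m} = \lambda_{\rho} + m(m+1) = (m+s)(m+1-s).
\]
The representation $\rho$ has an orthonormal basis of vectors $e_{m} = e_{\rho,m}$ of weight $m$, for $|m| \geq k$, such that
\begin{align}\label{eq ladder}
2\mathcal{X}e_{m} = \sqrt{B_{m}}\,e_{m+1} - \sqrt{B_{m-1}}\,e_{m-1}.
\end{align}
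We put $e_{m} = 0$ for $|m| < k$. We view the smooth vectors of $\rho$ as functions on $Y$, using Eisenstein series in the continuous spectrum. We can arrange that $e_{k} = \varphi_{\rho}$, and that $e_{-m} = (-1)^{m}\overline{e_{m}}$ if $k \geq 1$. Every $\phi \in C_{c}^{\infty}(Y)$ has the expansion
\begin{align}\label{eq spectral decomposition}
\phi = \frac{1}{A}\int_{Y}\phi + \int_{\Pi}\sum_{m \in \Z}\langle \phi,e_{\rho,m}\rangle\, e_{\rho,m}\,d\rho,
\end{align}
which converges absolutely and uniformly on compact sets, and Parseval's identity holds.

We let $\Pi^{\ev}$ be the union of the $\Pi_{k}$ with even $k \geq 0$. For $\rho \in \Pi^{\ev}$ we define $\omega_{\rho}$ by \eqref{eq omega maass} and \eqref{eq omega holomorphic}, and we set
\[
\langle \mu,\nu\rangle_{\rho} = \omega_{\rho}\Re\big(\mu(\varphi_{\rho})\overline{\nu(\varphi_{\rho})}\big), \qquad T_{\rho} = 1+\sqrt{|\lambda_{\rho}|}.
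\]
Then $|\lambda_{\rho}| \asymp T_{\rho}^{2}$ on $\Pi^{\ev}$, and $k \leq T_{\rho}$ for $\rho \in \Pi_{k}$.

\section{Analytic properties of the periods}\label{section periods}

Since a current is invariant under the geodesic flow, all its periods in a given representation are determined by one of them. In this section we make this precise and estimate the periods on average.

\begin{proposition}\label{proposition periods}
Let $\mu,\nu$ be geodesic currents, and let $\rho \in \Pi_{k}$. If $k$ is odd, then $\mu(e_{m}) = 0$ for all $m$. If $k$ is even, then
\[
\Re\big(\mu(e_{m})\overline{\nu(e_{m})}\big) = c_{m}(\rho)\langle\mu,\nu\rangle_{\rho}
\]
for all $m \in \Z$, with numbers $c_{m} = c_{m}(\rho) \geq 0$ which depend only on $\lambda_{\rho}$ and have the following properties.
\begin{enumerate}
\item We have $c_{k} = 1/\omega_{\rho}$, and $c_{m} = 0$ if $m$ is odd or $|m| < k$. Moreover, $c_{-m} = c_{m}$ and
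\begin{align}\label{eq recursion}
B_{m}c_{m} = B_{m+1}c_{m+2} \qquad (m \in \Z).
\end{align}
\item We have $mc_{m} \to 1$ as $m \to \infty$ through even integers.
\item For even $m \geq \max(2,k)$ we have $c_{m} \asymp B_{m}^{-1/2}$ with absolute implied constants. Furthermore,
\[
\sum_{m \in \Z}c_{m}^{2} \ll \frac{\log(2T_{\rho})}{T_{\rho}}.
\]
\end{enumerate}
\end{proposition}

\begin{remark}
The recursion for flow-invariant functionals which underlies \eqref{eq recursion} is classical, see Guillemin and Kazhdan \cite{guilleminkazhdan} and Zelditch \cite{zelditch}. The factor $\omega_{\rho}$ was chosen so that the second property holds.
\end{remark}

\begin{proof}[Proof of Proposition \ref{proposition periods}]
The invariance under $k_{\pi}$ gives $\mu(e_{m}) = 0$ for odd $m$. The invariance under the geodesic flow gives $\mu(\mathcal{X}e_{m+1}) = 0$, so by \eqref{eq ladder} we have
\begin{align}\label{eq period recursion}
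\sqrt{B_{m+1}}\,\mu(e_{m+2}) = \sqrt{B_{m}}\,\mu(e_{m}) \qquad (|m+1| \geq k).
\end{align}
If $k$ is odd, then $B_{k-1} = 0$ implies $\mu(e_{k+1}) = 0$. Hence $\mu(e_{m}) = 0$ for all $m > 0$, and by conjugation for all $m$.

Let $k$ be even. The numbers $\alpha_{m} = \Re(\mu(e_{m})\overline{\nu(e_{m})})$ satisfy $B_{m}\alpha_{m} = B_{m+1}\alpha_{m+2}$. For $|m+1| \geq k$ this follows from \eqref{eq period recursion}, and otherwise both sides vanish because $B_{k-1} = B_{-k} = 0$. Since $\alpha_{-k} = \alpha_{k}$ and $B_{-m-1} = B_{m}$, we have $\alpha_{-m} = \alpha_{m}$ for all $m$. Thus $\alpha_{m} = c_{m}\langle\mu,\nu\rangle_{\rho}$, where the $c_{m}$ are determined by (1). In terms of Pochhammer symbols, $\omega_{\rho}c_{k+2j}$ equals
\[
\frac{\left(\frac{s}{2}\right)_{j}\left(\frac{1-s}{2}\right)_{j}}{\left(\frac{1+s}{2}\right)_{j}\left(1-\frac{s}{2}\right)_{j}} \quad \text{if } k = 0, \qquad\qquad \frac{(k)_{j}\left(\frac{1}{2}\right)_{j}}{\left(k+\frac{1}{2}\right)_{j}(1)_{j}} \quad \text{if } k \geq 2.
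\]
As $(a)_{j} \sim \Gamma(j)j^{a}/\Gamma(a)$ for $j \to \infty$, both expressions are asymptotic to $\omega_{\rho}/2j$. This proves (2).

By (2) we have $c_{m}^{2}B_{m} \to 1$ along even $m$. For even $m \geq \max(2,k)$ the recursion gives
\[
\frac{c_{m+2}^{2}B_{m+2}}{c_{m}^{2}B_{m}} = \frac{B_{m}B_{m+2}}{B_{m+1}^{2}} = \left(1-\frac{1}{(m+1+s)^{2}}\right)\left(1-\frac{1}{(m+2-s)^{2}}\right).
\]
If $m = \max(2,k)+2j$, then $|m+1+s|$ and $|m+2-s|$ are both at least $2j+2$. Hence every tail of the product of these quotients is bounded above and below by positive absolute constants, which shows $c_{m}^{2}B_{m} \asymp 1$.

For $k = 0$ we have $c_{0} = c_{2}(\lambda_{\rho}+2)/\lambda_{\rho} \ll c_{2}$, and therefore
\[
\sum_{m \in \Z} c_{m}^{2} \ll \sum_{m \geq 2}\frac{1}{\lambda_{\rho}+m^{2}} \ll \frac{1}{T_{\rho}}.
\]
For $k \geq 2$ the sum is $\ll \sum_{j \geq 1}\frac{1}{j(j+2k-1)} \ll \log(2k)/k$, and $k \asymp T_{\rho}$.
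\end{proof}

For a current $\mu$ we let $M(\mu)$ be the supremum over $z \in \H$ of the $\mu^{G}$-measure of the set of unit vectors based in the disc $D(z,2)$ of radius $2$ around $z$. It is finite since $\mu$ has compact support. If $X$ is closed, then $M(\mu) \ll \ell(\mu)$.

\begin{proposition}\label{proposition mean square}
For every geodesic current $\mu$ and $T \geq 2$ we have
\[
\int_{\substack{\rho \in \Pi^{\ev} \\ T_{\rho} \leq T}}\langle\mu,\mu\rangle_{\rho}\,d\rho \ll \ell(\mu)M(\mu)\,T^{2}.
\]
In particular, $\int_{\Pi^{\ev}}|\langle\mu,\nu\rangle_{\rho}|\,T_{\rho}^{-2-\delta}\,d\rho$ is finite for all currents $\mu,\nu$ and all $\delta > 0$.
\end{proposition}

\begin{proof}
We use the standard argument with Bessel's inequality, in a weight which occurs in all the representations under consideration. Choose an even integer $m$ with $T \leq m \leq T+2$. If $T_{\rho} \leq T$, then $c_{m}(\rho) \gg 1/T$ by Proposition~\ref{proposition periods}, so
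\begin{align}\label{eq single weight}
\langle\mu,\mu\rangle_{\rho} \ll T\,|\mu(e_{\rho,m})|^{2}.
\end{align}

Let $r = 1/(4T)$, and let $V$ be the area of a disc of radius $r$. We define a function $h$ on $G$ by $h(k_{\theta}a_{t}k_{\theta'}) = e^{-im(\theta+\theta')}/V$ for $0 < t < r$, and by $h = 0$ elsewhere. The operator $\rho(h)$ is an average of the $\rho(a_{t})$ with $0 < t < r$, composed on both sides with the projection to weight $m$. Hence $R(h)e_{\rho,m} = \sigma_{\rho}e_{\rho,m}$, where $\sigma_{\rho}$ is an average of the matrix coefficients $\langle\rho(a_{t})e_{m},e_{m}\rangle$. By \eqref{eq ladder}, the norm of $\mathcal{X}e_{m}$ in $\rho$ is $\sqrt{(\lambda_{\rho}+m^{2})/2} \leq 2T$. It follows that $|\sigma_{\rho}-1| \leq 2rT = 1/2$.

By unfolding we obtain
\[
\sigma_{\rho}\,\mu(e_{\rho,m}) = \int_{Y}e_{\rho,m}(y)\Phi(y)\,dy, \qquad \Phi(y) = \int_{G}h(x^{-1}y)\,d\mu^{G}(x).
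\]
The function $\Phi$ has compact support in $Y$, and $\int_{Y}|\Phi| \leq \ell(\mu)$. A geodesic which meets $D(z,r)$ has length at most $2r$ in this disc and length at least $2$ in $D(z,2)$. Therefore $|\Phi| \leq rM(\mu)/V \ll M(\mu)T$. Bessel's inequality now gives
\[
\int_{T_{\rho} \leq T}|\mu(e_{\rho,m})|^{2}\,d\rho \leq 4\int_{Y}|\Phi|^{2} \ll \ell(\mu)M(\mu)\,T.
\]
Together with \eqref{eq single weight}, this proves the first assertion. The second one follows by a dyadic decomposition, since $2|\langle\mu,\nu\rangle_{\rho}| \leq \langle\mu,\mu\rangle_{\rho}+\langle\nu,\nu\rangle_{\rho}$.
\end{proof}

\section{The spectral expansion of the intersection form}\label{section expansion}

We begin with the transform which will give the contribution of a single representation. For a weight function $F$ we put $w_{F}(\theta) = F(|\theta|)|\sin\theta|$ on $[-\pi,\pi]$. Its Fourier coefficients are
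\[
\widehat{w}_{F}(m) = \frac{1}{\pi}\int_{0}^{\pi}F(\theta)\sin(\theta)\cos(m\theta)\,d\theta,
\]
and for $\rho \in \Pi^{\ev}$ we define
\[
\widehat{F}(\rho) = \sum_{m \in \Z}\widehat{w}_{F}(m)c_{m}(\rho).
\]
We will also need the numbers
\[
d_{F}(m) = \frac{1}{\pi}\int_{0}^{\pi}\big(\sin(\theta)F'(\theta)\big)'\cos(m\theta)\,d\theta,
\]
and the norm $N(F)$ of $(\sin(\theta)F'(\theta))'$ in $L^{2}(0,\pi)$. The sequences $\widehat{w}_{F}(m)$, $d_{F}(m)$ and $c_{m}(\rho)$ are all square summable.

\begin{lemma}\label{lemma transform}
For every weight function $F$ and every $\rho \in \Pi^{\ev}$ we have
\begin{align}\label{eq green identity}
\lambda_{\rho}\widehat{F}(\rho) - \sum_{m \in \Z}d_{F}(m)c_{m}(\rho) = \frac{2}{\pi}F(0).
\end{align}
In particular, the following statements hold.
\begin{enumerate}
\item If $F(\theta) = P_{n}(\cos\theta)$ with even $n \geq 0$, then
\[
\widehat{F}(\rho) = \frac{2}{\pi}\cdot\frac{1}{\lambda_{\rho}+n(n+1)}.
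\]
\item If $F(0) = 0$, then $\widehat{F}(\rho) \ll N(F)\,T_{\rho}^{-5/2}\sqrt{\log(2T_{\rho})}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $S_{j} = \frac{1}{\pi}\int_{0}^{\pi}F(\theta)\sin(j\theta)\,d\theta$. Then $2\widehat{w}_{F}(m) = S_{m+1}-S_{m-1}$. We integrate by parts twice in the definition of $d_{F}(m)$. There are no boundary terms, because $\sin\theta$ vanishes at $0$ and $\pi$, and we get
\[
2d_{F}(m) = -m(m+1)S_{m+1} + m(m-1)S_{m-1}.
\]
Consequently,
\[
\lambda_{\rho}\widehat{w}_{F}(m) - d_{F}(m) = \frac{1}{2}\left(B_{m}S_{m+1} - B_{m-1}S_{m-1}\right).
\]
We multiply this by $c_{m}$ and sum over the even $m$ with $|m| \leq J$, where $J$ is even. By \eqref{eq recursion} the sum telescopes to
\[
\frac{1}{2}\left(B_{J}c_{J}S_{J+1} - B_{-J-1}c_{-J}S_{-J-1}\right) = B_{J}c_{J}S_{J+1}.
\]
As $J \to \infty$, we have $B_{J}c_{J} \sim J$ by Proposition~\ref{proposition periods}. Since $J+1$ is odd and $F(\pi) = F(0)$, partial integration gives $S_{J+1} = \frac{2F(0)}{\pi(J+1)} + O(J^{-2})$. This proves \eqref{eq green identity}.

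For $F(\theta) = P_{n}(\cos\theta)$ we have $F(0) = 1$, and Legendre's differential equation says that $d_{F}(m) = -n(n+1)\widehat{w}_{F}(m)$. This gives (1). Finally, (2) follows from \eqref{eq green identity}, the Cauchy--Schwarz inequality and Proposition~\ref{proposition periods}(3).
\end{proof}

\begin{theorem}\label{theorem expansion}
Let $\mu,\nu$ be geodesic currents on $X$, and let $F$ be a weight function with $F(0) = 0$. Then
\[
i_{F}(\mu,\nu) = \widehat{w}_{F}(0)\,\frac{\ell(\mu)\ell(\nu)}{A} + \int_{\Pi^{\ev}}\widehat{F}(\rho)\langle\mu,\nu\rangle_{\rho}\,d\rho,
\]
and the integral converges absolutely.
\end{theorem}

\begin{remark}
No transversality is required of $\mu$ and $\nu$. For example, they may be the same closed geodesic, in which case every double point is counted twice.
\end{remark}

\begin{proof}[Proof of Theorem \ref{theorem expansion}]
The absolute convergence follows from Lemma~\ref{lemma transform}(2) and Proposition~\ref{proposition mean square}.

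Suppose first that $F$ vanishes near $0$ and $\pi$, so that $w_{F}$ is a smooth periodic function. The map $(t,\theta,t') \mapsto a_{t}k_{\theta}a_{t'}$, where $0 < |\theta| < \pi$, is a diffeomorphism onto the open set of unit vectors whose geodesic crosses the geodesic through the identity transversally. In these coordinates the Haar measure is $|\sin\theta|\,dt\,d\theta\,dt'/2\pi$, compare \cite{jungsardari}, Section~2. Indeed, this is clear at $t' = 0$, and the density does not depend on $t'$. We choose an even real function $\psi \in C_{c}^{\infty}(\R)$ with integral $1$ and define $f \in C_{c}^{\infty}(G)$ by
\[
f(a_{t}k_{\theta}a_{t'}) = \psi(t)F(|\theta|)\psi(t'),
\]
extended by zero. Then $f(x^{-1}) = f(x)$, and $R(f) = R_{\psi}R_{w}R_{\psi}$ with
\[
R_{\psi} = \int_{\R}\psi(t)R(a_{t})\,dt, \qquad R_{w} = \frac{1}{2\pi}\int_{-\pi}^{\pi}w_{F}(\theta)R(k_{\theta})\,d\theta.
\]
The function $\phi(x) = \int_{G}f(x^{-1}y)\,d\nu^{G}(y)$ lies in $C_{c}^{\infty}(Y)$. If $x$ and $y$ run along two geodesics in $\H$, then the integral of $f(x^{-1}y)$ is $F(\theta)$ if they cross at the angle $\theta$, and $0$ if they do not cross. Hence
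\[
\mu(\phi) = \int_{\Gamma\backslash(G\times G)}f(x^{-1}y)\,d\mu^{G}(x)\,d\nu^{G}(y) = i_{F}(\mu,\nu).
\]

Now we insert \eqref{eq spectral decomposition}. Since $\int_{Y}\phi = \widehat{w}_{F}(0)\ell(\nu)$, the constant function gives the first term of the theorem. Let $\rho \in \Pi$, and let $\psi_{mn} = \overline{\psi_{nm}}$ be the matrix of the self-adjoint operator $R_{\psi}$ on $\rho$, so that $R_{\psi}e_{m} = \sum_{n}\psi_{mn}e_{n}$. Unfolding and the invariance of $\nu$ under the geodesic flow give
\[
\overline{\langle\phi,e_{m}\rangle} = \nu(R(f)e_{m}) = \nu(R_{w}R_{\psi}e_{m}) = \sum_{n}\widehat{w}_{F}(n)\psi_{mn}\nu(e_{n}).
\]
Using the invariance of $\mu$ in the form $\mu(R_{\psi}e_{n}) = \mu(e_{n})$, we find
\[
\sum_{m}\langle\phi,e_{m}\rangle\mu(e_{m}) = \sum_{n}\widehat{w}_{F}(n)\overline{\nu(e_{n})}\sum_{m}\psi_{nm}\mu(e_{m}) = \sum_{n}\widehat{w}_{F}(n)\mu(e_{n})\overline{\nu(e_{n})}.
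\]
The double series converges absolutely for fixed $\rho$. Indeed, the periods are bounded by Proposition~\ref{proposition periods}, the sum $\sum_{m}|\psi_{nm}|$ grows at most polynomially in $n$ because $R_{\psi}$ is continuous on smooth vectors, and $\widehat{w}_{F}(n)$ decays rapidly. By Proposition~\ref{proposition periods}, the real part of the last expression is $\widehat{F}(\rho)\langle\mu,\nu\rangle_{\rho}$ for $\rho \in \Pi^{\ev}$, and $0$ otherwise. As $\mu(\phi)$ is real, the theorem holds for such $F$.

For general $F$ we choose a smooth function $\chi: \R \to [0,1]$ with $\chi = 0$ on $(-\infty,1]$ and $\chi = 1$ on $[2,\infty)$, and we apply the above to $F_{\varepsilon}(\theta) = F(\theta)\chi(\sin(\theta)/\varepsilon)$. The difference $F-F_{\varepsilon}$ is supported where $\sin\theta \leq 2\varepsilon$. Since $F(0) = F(\pi) = 0$, its $j$-th derivative is $O(\varepsilon^{1-j})$ for $0 \leq j \leq 2$. Hence $(\sin(\theta)(F-F_{\varepsilon})')'$ is bounded, and $N(F-F_{\varepsilon}) \ll \sqrt{\varepsilon}$. By Lemma~\ref{lemma transform}(2) and Proposition~\ref{proposition mean square}, the right-hand side of the formula for $F_{\varepsilon}$ tends to the one for $F$ as $\varepsilon \to 0$. The same is true of the left-hand side, because $F_{\varepsilon} \to F$ uniformly.
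\end{proof}

\begin{corollary}\label{corollary expansion}
Let $n \geq 2$ be even, and let $F_{n}(\theta) = 1-P_{n}(\cos\theta)$. For all geodesic currents $\mu,\nu$ we have
\[
\frac{\pi}{2}\,i_{F_{n}}(\mu,\nu) = \frac{\ell(\mu)\ell(\nu)}{A} + \int_{\Pi^{\ev}}\left(\frac{1}{\lambda_{\rho}}-\frac{1}{\lambda_{\rho}+n(n+1)}\right)\langle\mu,\nu\rangle_{\rho}\,d\rho.
\]
Moreover, $i_{F_{n}}(\mu,\nu) \to i(\mu,\nu)$ as $n \to \infty$.
\end{corollary}

\begin{proof}
We have $F_{n}(0) = 0$ and $\widehat{w}_{F_{n}}(0) = \frac{1}{\pi}\int_{-1}^{1}(1-P_{n}(x))\,dx = 2/\pi$, so the formula follows from Theorem~\ref{theorem expansion} and Lemma~\ref{lemma transform}(1). The limit follows by dominated convergence, since $|P_{n}(\cos\theta)| \leq 1$ and $P_{n}(\cos\theta) \to 0$ for $0 < \theta < \pi$.
\end{proof}

For closed $X$ this is Theorem~\ref{theorem expansion introduction}.

\section{The gradient of the length function}\label{section gradient}

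The tangent vectors to Teichm\"uller space at $X$ are the harmonic Beltrami differentials $v = y^{2}\overline{f(z)}\,d\bar{z}/dz$, where $z = x+iy$ and $f(z)dz^{2}$ is a cuspidal holomorphic quadratic differential. If $\varphi(z,\xi) = f(z)\xi^{2}$ is the corresponding function on $Y$, then $\|v\|_{\WP}^{2} = \int_{Y}|\varphi|^{2}$. The first variation of length is
\begin{align}\label{eq gardiner}
d\ell_{\mu}(v) = \Re\mu(\varphi).
\end{align}
For closed geodesics this is Gardiner's formula \cite{gardiner}, written as an integral along the geodesic. It extends to measured laminations, because their lengths are limits of lengths of weighted simple closed geodesics together with their derivatives, see \cite{kerckhoff}. For an arbitrary current we take \eqref{eq gardiner} as the definition of $d\ell_{\mu}$ and of the dual vector $\nabla\ell_{\mu}$. The functions $\varphi_{\rho}$ and $i\varphi_{\rho}$ with $\rho \in \Pi_{2}$ give a real orthonormal basis of the tangent space, so
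\begin{align}\label{eq pairing by periods}
\langle\nabla\ell_{\mu},\nabla\ell_{\nu}\rangle_{\WP} = \sum_{\rho \in \Pi_{2}}\Re\big(\mu(\varphi_{\rho})\overline{\nu(\varphi_{\rho})}\big).
\end{align}

Next, we consider the pairing $E(\mu,\nu) = 2\langle(\Delta+2)^{-1}\mu,\nu\rangle$ of the projections of $\mu$ and $\nu$ to $X$, that is,
\begin{align}\label{eq energy}
E(\mu,\nu) = \frac{\ell(\mu)\ell(\nu)}{A} + \int_{\Pi_{0}}\frac{2}{\lambda_{\rho}+2}\Re\big(\mu(\varphi_{\rho})\overline{\nu(\varphi_{\rho})}\big)\,d\rho.
\end{align}
For real functions $\phi$ in the Sobolev space $H^{1}(X)$ we put
\[
Q(\phi) = \int_{X}\left(\phi^{2}+\frac{1}{2}|d\phi|^{2}\right).
\]

\begin{theorem}\label{theorem gradient}
For all geodesic currents $\mu,\nu$ on $X$ the integral in \eqref{eq energy} converges absolutely, and
\[
\langle\nabla\ell_{\mu},\nabla\ell_{\nu}\rangle_{\WP} = E(\mu,\nu) - 2\,i_{\sin}(\mu,\nu).
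\]
If $\mu$ is a measured lamination, then
\begin{align}\label{eq variational}
\|\nabla\ell_{\mu}\|_{\WP}^{2} = \sup_{0 \neq \phi \in C_{c}^{\infty}(X,\R)}\frac{\mu(\phi)^{2}}{Q(\phi)} \geq \frac{\ell(\mu)^{2}}{A}.
\end{align}
\end{theorem}

\begin{remark}
The form $E$ is positive semi-definite on the real vector space spanned by the currents. Hence the dimension of a subspace on which $i_{\sin}$ is negative definite is at most the dimension of Teichm\"uller space.
\end{remark}

\begin{proof}[Proof of Theorem \ref{theorem gradient}]
We apply Theorem~\ref{theorem expansion} to $F(\theta) = \sin\theta$. Then $w_{F}(\theta) = \sin^{2}\theta$, whose only non-zero Fourier coefficients are $\widehat{w}_{F}(0) = 1/2$ and $\widehat{w}_{F}(\pm 2) = -1/4$. Thus $2\widehat{F}(\rho) = c_{0}(\rho)-c_{2}(\rho)$, and Proposition~\ref{proposition periods}(1) gives
\[
2\,\omega_{\rho}\widehat{F}(\rho) = \begin{cases} 2/(\lambda_{\rho}+2), & \text{if } \rho \in \Pi_{0}, \\ -1, & \text{if } \rho \in \Pi_{2}, \\ 0, & \text{if } \rho \in \Pi_{k} \text{ with } k \geq 4. \end{cases}
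\]
Comparing with \eqref{eq pairing by periods} and \eqref{eq energy}, we obtain the first assertion.

For a measured lamination we have $i_{\sin}(\mu,\mu) = 0$, so $\|\nabla\ell_{\mu}\|_{\WP}^{2} = E(\mu,\mu) \geq \ell(\mu)^{2}/A$. Now $Q$ is the quadratic form of the operator $(\Delta+2)/2$. By the spectral theorem, $E(\mu,\mu)$ is the square of the norm of the functional $\phi \mapsto \mu(\phi)$ with respect to $Q$. Since $X$ is complete, $C_{c}^{\infty}(X)$ is dense in $H^{1}(X)$, and \eqref{eq variational} follows.
\end{proof}

This proves Theorem~\ref{theorem gradient introduction}. The inequality in \eqref{eq variational} corresponds to the test function $\phi = 1$. We can do a little better, because a lamination avoids a definite part of the surface.

\begin{proposition}\label{proposition lower bound}
Let $\kappa = 3-\frac{7}{2\sqrt{3}} = 0.9792\ldots$. Every measured lamination $\mu$ on $X$ satisfies
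\[
\|\nabla\ell_{\mu}\|_{\WP} \geq \frac{\ell(\mu)}{\sqrt{\kappa A}}.
\]
\end{proposition}

\begin{proof}
The support of $\mu$ is contained in a geodesic lamination whose complement consists of $A/\pi$ ideal triangles. The inscribed disc of an ideal triangle has radius $r = \frac{1}{2}\log 3$, so $c = \cosh r$ equals $2/\sqrt{3}$. On each of these discs we put $\phi = \cosh(t)/c$, where $t$ is the distance from the centre, and we put $\phi = 1$ on the rest of $X$. Then $\mu(\phi) = \ell(\mu)$.

On a disc we have $(\Delta+2)\phi = 0$. By Green's formula, the disc contributes $\pi\sinh(r)\tanh(r) = \pi(c^{2}-1)/c$ to $Q(\phi)$. This is smaller than its area $2\pi(c-1)$ by $\pi(c-1)^{2}/c$. Therefore
\[
Q(\phi) = A\left(1-\frac{(c-1)^{2}}{c}\right) = \kappa A.
\]
The Lipschitz function $\phi$ is a limit of functions in $C_{c}^{\infty}(X)$, both in $H^{1}(X)$ and uniformly on the support of $\mu$. So the claim follows from \eqref{eq variational}.
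\end{proof}

The formula \eqref{eq variational} also gives upper bounds. They show that little is lost in Proposition~\ref{proposition lower bound}.

\begin{example}\label{example pants}
Let $X$ be a closed surface of genus $g$ with a pants decomposition $\mu$ all of whose $3g-3$ curves have length $L = 4\arsinh(6/5)$. We claim that
\begin{align}\label{eq upper bound}
\|\nabla\ell_{\mu}\|_{\WP} < \frac{\ell(\mu)}{0.85\,\sqrt{A}}.
\end{align}

Each pair of pants consists of two right-angled hexagons with three alternate sides of length $L/2$. The other three sides have length $2r$, where $\sinh(r)\sinh(L/4) = 1/2$, that is, $\sinh r = 5/12$. The open $r$-neighbourhoods of the three sides of length $L/2$ are disjoint. None of them meets the opposite side of the hexagon, since every point of that side is within distance $r$ of one of the other two. Hence the curves of $\mu$ have disjoint embedded collars with the metric $dt^{2}+\cosh^{2}(t)\,du^{2}$, where $|t| < r$ and $u \in \R/L\Z$.

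We put
\[
\beta = \arctan(\sinh r)+\frac{\sinh r}{\cosh^{2}r} = \arctan\frac{5}{12}+\frac{60}{169} > 0.749
\]
and $h(t) = 1+\sinh(t)(\arctan(\sinh t)-\beta)$. Then $(\cosh(t)h')' = 2\cosh(t)h$, and we have $h(0) = 1$, $h'(0) = -\beta$ and $h'(r) = 0$. For a smooth function $\eta$ on $[0,r]$, partial integration gives
\[
\int_{0}^{r}\left(\eta h+\frac{1}{2}\eta'h'\right)\cosh(t)\,dt = \frac{\beta}{2}\,\eta(0).
\]
Using this for $\eta$ and for $h$ itself, we deduce from the Cauchy--Schwarz inequality that
\[
\int_{0}^{r}\left(\eta^{2}+\frac{1}{2}\eta'^{2}\right)\cosh(t)\,dt \geq \frac{\beta}{2}\,\eta(0)^{2}.
\]
We apply this on both sides of each curve and integrate over $u$. For every smooth real function $\phi$ on $X$ this yields $Q(\phi) \geq \beta\mu(\phi^{2}) \geq \beta\mu(\phi)^{2}/\ell(\mu)$. By \eqref{eq variational} we obtain
\[
\frac{\ell(\mu)^{2}}{\|\nabla\ell_{\mu}\|_{\WP}^{2}} \geq \beta\,\ell(\mu) = \frac{3\beta}{\pi}\arsinh(6/5)\,A > 0.725\,A,
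\]
where we used $\arsinh(6/5) > 1.015$. Since $0.85^{2} < 0.725$, this proves \eqref{eq upper bound}.
\end{example}

\section{Applications: The Thurston metric and equidistribution of closed geodesics}\label{section applications}

\subsection{The Thurston metric}
Let $\mathcal{T}$ be the Teichm\"uller space of complete hyperbolic metrics of finite area $A$ on an oriented surface, and assume that it is not a point. For a tangent vector $v$ at $X \in \mathcal{T}$ the Thurston norm is
\[
\|v\|_{\Th} = \max_{\mu}\, d\log\ell_{\mu}(v),
\]
where $\mu$ runs over the non-zero compactly supported measured laminations. We need two results of Thurston \cite{thurston}, see also \cite{papadopoulossu}. The first one is that $d_{\Th}$ is the length metric of this continuous norm. The second one, Theorem~5.1 in \cite{thurston}, is that $\mu \mapsto d\log\ell_{\mu}$ embeds the sphere of projective measured laminations as the boundary of a convex neighbourhood of the origin in the cotangent space at $X$.

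\begin{theorem}\label{theorem thurston}
For all $X,X' \in \mathcal{T}$ we have
\[
d_{\WP}(X,X') \leq \sqrt{\kappa A}\;d_{\Th}(X,X'),
\]
with $\kappa$ as in Proposition~\ref{proposition lower bound}. If the surface is closed, then there are $X,X' \in \mathcal{T}$ with $d_{\WP}(X,X') > 0.85\sqrt{A}\,d_{\Th}(X,X')$.
\end{theorem}

\begin{proof}
We identify tangent and cotangent vectors by means of the Weil--Petersson metric. Then the vectors $\nabla\log\ell_{\mu}$ form the boundary of a compact convex neighbourhood $C$ of the origin, and $\|\cdot\|_{\Th}$ is the support function of $C$.

Let $v \neq 0$. The ray through $v$ meets the boundary of $C$ in a point $\nabla\log\ell_{\mu}$. By Proposition~\ref{proposition lower bound} we have
\[
\|v\|_{\Th} \geq \langle\nabla\log\ell_{\mu},v\rangle_{\WP} = \|\nabla\log\ell_{\mu}\|_{\WP}\|v\|_{\WP} \geq \frac{\|v\|_{\WP}}{\sqrt{\kappa A}}.
\]
Integrating along paths from $X$ to $X'$ gives the first assertion.

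For the second one, let $X$ and $\mu$ be as in Example~\ref{example pants}. Let $v$ be the outer normal, of Weil--Petersson norm $1$, to a supporting hyperplane of $C$ at $\nabla\log\ell_{\mu}$. Then
\[
\|v\|_{\Th} = \langle\nabla\log\ell_{\mu},v\rangle_{\WP} \leq \|\nabla\log\ell_{\mu}\|_{\WP} < \frac{1}{0.85\,\sqrt{A}}.
\]
Along a smooth path $X_{t}$ starting at $X$ with velocity $v$ we have $d_{\WP}(X,X_{t}) = t+o(t)$ and $d_{\Th}(X,X_{t}) \leq t\|v\|_{\Th}+o(t)$. So we can take $X' = X_{t}$ for small $t > 0$.
\end{proof}

Since $\sqrt{\kappa} < 0.99$, this proves Theorem~\ref{theorem thurston introduction}.

\subsection{Equidistribution of closed geodesics}
In this last part $X$ is closed, so that $\Pi$ is discrete. We use the weight $\sin^{2}\theta$, for which every $\rho \in \Pi^{\ev}$ makes a non-zero contribution, and only the quadratic differentials make a negative one.

\begin{proposition}\label{proposition sine square}
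For every geodesic current $\mu$ on $X$ we have
\[
\frac{3\pi}{4}\,i_{\sin^{2}}(\mu,\mu) + \frac{9}{8}\|\nabla\ell_{\mu}\|_{\WP}^{2} - \frac{\ell(\mu)^{2}}{A} = \sum_{\rho \in \Pi^{\ev}\setminus\Pi_{2}}\frac{6}{\lambda_{\rho}(\lambda_{\rho}+6)}\langle\mu,\mu\rangle_{\rho},
\]
and all the coefficients on the right-hand side are positive.
\end{proposition}

\begin{proof}
This is Corollary~\ref{corollary expansion} for $n = 2$, since $F_{2}(\theta) = \frac{3}{2}\sin^{2}\theta$. For $\rho \in \Pi_{2}$ we have $\lambda_{\rho} = -2$ and $\omega_{\rho} = 3/2$, so by \eqref{eq pairing by periods} these representations contribute $-\frac{9}{8}\|\nabla\ell_{\mu}\|_{\WP}^{2}$. All other $\rho \in \Pi^{\ev}$ have $\lambda_{\rho} > 0$ or $\lambda_{\rho} \leq -12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem equidistribution introduction}]
Suppose that the two conditions hold. By \eqref{eq pairing by periods} and Proposition~\ref{proposition sine square} we have $\langle\mu_{j},\mu_{j}\rangle_{\rho} \to 0$ for every $\rho \in \Pi^{\ev}$. By Proposition~\ref{proposition periods} this implies $\mu_{j}(e_{\rho,m}) \to 0$ for all $\rho \in \Pi$ and all $m$. Together with the constants, the functions $e_{\rho,m}$ span a dense subspace of $C(Y)$. Hence $\mu_{j}$ converges weakly to the normalized volume.

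Conversely, suppose that $\mu_{j}$ converges weakly to the normalized volume. Then $\langle\mu_{j},\mu_{j}\rangle_{\rho} \to 0$ for every $\rho \in \Pi^{\ev}$, and in particular $\nabla\ell_{\mu_{j}} \to 0$. The coefficients in Proposition~\ref{proposition sine square} are $O(T_{\rho}^{-4})$, and the bound of Proposition~\ref{proposition mean square} is uniform in $j$ because $M(\mu_{j}) \ll 1$. So the series in Proposition~\ref{proposition sine square} converges uniformly in $j$ and tends to $0$. This gives $i_{\sin^{2}}(\mu_{j},\mu_{j}) \to 4/(3\pi A)$.
\end{proof}

\end{document}
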